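# When does quasi-isomorphism imply bordism? Wu classes of exact Lagrangians and sharp dimension bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an isomorphism of closed exact Lagrangians in the ungraded mod 2 Fukaya category of any Liouville manifold X preserves Wu classes. This gives a criterion for isomorphic Lagrangians to be bordant in X. It involves about log₂ d explicit cohomology classes on only one of the two Lagrangians, where d is their dimension. Over ℤ the criterion is empty for d ≤ 9. We show that this bound is optimal: in every dimension d ≥ 10 there are Lagrangians that are isomorphic over ℤ but not bordant in X. Over 𝔽₂ the corresponding threshold is d = 5. The examples come from an affine cubic hypersurface in which SU(3) and S³×S⁵ are isomorphic Lagrangians.

## 1. Introduction

Throughout, X is a Liouville manifold of dimension 2d, and L, K ⊂ X are closed connected exact Lagrangians. Cohomology has 𝔽₂ coefficients unless stated otherwise, and 𝔑 denotes unoriented bordism.

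We call L and K **𝔽₂-isomorphic** if they are isomorphic in the ungraded Donaldson–Fukaya category over 𝔽₂. This needs no extra structure on X, L or K.

We call them **ℤ-isomorphic** if they are isomorphic over ℤ for some brane structures. These consist of relative Pin structures for a common background class b ∈ H²(X), so that b restricts to w₂(L) and w₂(K), together with either gradings or orientations. A ℤ-isomorphism reduces to an 𝔽₂-isomorphism.

### Previous results

It is classical that isomorphic Lagrangians are homologous. In the oriented integral case they therefore have the same Pontryagin numbers [PS1, §1.3]. Stiefel–Whitney numbers are not covered by that argument.

Porcelli and Smith [PS2] assume that 2c₁(X) = 0, that L and K are both branes for an oriented graded tangential pair (Θ,Φ), and that they are isomorphic over ℤ. Their main theorems say that L and K are then bordant over X, in a theory determined by (Θ,Φ), provided that a sequence of obstructions
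$$[\mathcal O_i]\in H^i\big(L;\Omega^{(\Theta,\Phi)}_{i-1}\big)$$
vanishes. These obstructions are defined by Floer moduli spaces of the pair (L,K).

The strongest later results known to me are [PS3, PS4]. For pairs of infinite loop spaces, they lift the isomorphism to the spectral Fukaya category after twisting by a rank one spectral local system. The bordism classes then agree up to a 2-primary error governed by the Hopf map. They also prove the following.

- If L and K are both stably framed, they are complex bordant over X.
- If these framings are compatible with a stable framing of X, then L and K are stably homotopy equivalent.
- If X is polarised, a tangential structure on one Lagrangian constrains the stable Gauss map of the other.

All these results assume gradings and an isomorphism over ℤ. They do not decide whether isomorphic Lagrangians are always bordant in the unoriented sense, a question that lives entirely at the prime 2.

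### New results

The Wu classes vᵢ of a closed manifold V are defined by ⟨vᵢx,[V]⟩ = ⟨Sqⁱx,[V]⟩. They satisfy w = Sq v.

**Theorem A.** *For any L, K, any α ∈ HF(L,K), β ∈ HF(K,L) and any i ≥ 0,*
$$\langle v_i(L)\cdot\beta\alpha,[L]\rangle=\langle v_i(K)\cdot\alpha\beta,[K]\rangle .\tag{1}$$
*If α and β are inverse isomorphisms, the ring isomorphism κ: H\*(L) → H\*(K), κ(x) = αxβ, sends vᵢ(L) to vᵢ(K) for every i.*

Let o_j(L) be the image of $v_{2^j}(L)$ in the cokernel of $H^{2^j}(X)\to H^{2^j}(L)$. It depends only on the inclusion L ⊂ X.

**Theorem B.**

1. *Let L and K be 𝔽₂-isomorphic. Suppose that d ≤ 4, or that o_j(L) = 0 whenever 2^{j+1} < d. Then [L] = [K] in 𝔑_d(X).*
2. *Let L and K be ℤ-isomorphic. Suppose that o_j(L) = 0 whenever 8 ≤ 2^{j+1} < d−1. This condition is empty for d ≤ 9. Then [L] = [K] in 𝔑_d(X).*
3. *If the isomorphism in (2) is one of oriented branes, then [L] − [K] ∈ Ω_d^{SO}(X) has odd order. Hence L and K are oriented bordant as manifolds, and they are oriented bordant in X if H_\*(X;ℤ) has no odd torsion.*

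For ordinary bordism, this replaces the obstructions of [PS2] by a few classical characteristic classes, and there is no 2-primary error. Part (1) needs no grading, orientation, polarisation or tangential structure, and no hypothesis on K.

For example, suppose w(L) = w(E)|_L for a real vector bundle E on X, as when L is stably parallelisable. Then every K that is 𝔽₂-isomorphic to L has w(K) = w(E)|_K and is bordant to L in X.

The unconditional ranges d ≤ 4 and d ≤ 9 use only a small part of Theorem A. Their interest is that both are optimal.

**Theorem C.**

1. *The hypersurface Y = {M ∈ Mat₃(ℂ) : det M − M₃₃/3 = 1} contains ℤ-isomorphic Lagrangians diffeomorphic to SU(3) and S³×S⁵.*
2. *For every d ≥ 10 there is a Weinstein manifold X with 2c₁(X) = 0 containing graded ℤ-isomorphic Lagrangians with [L] ≠ [K] in 𝔑_d(X). For d = 10 they are orientable and w₄w₆[L] ≠ w₄w₆[K], so they are not even abstractly bordant. When 4 divides d, they are spin and b = 0.*
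3. *For every d ≥ 5 there are 𝔽₂-isomorphic Lagrangians with [L] ≠ [K] in 𝔑_d(X). For d = 5 they are an S³-bundle over S² and the Wu manifold SU(3)/SO(3).*

This has two consequences for the earlier work.

First, consider the spin examples in (2). They are branes for the universal oriented graded pair of [PS2]. They are not isomorphic in its spectral Fukaya category, nor in that of any other oriented graded pair, since by [PS2] they would then be bordant in X. So the obstructions [𝒪ᵢ] cannot always be killed by changing (Θ,Φ). Likewise, the 2-primary error in [PS3, PS4] cannot be removed, even in unoriented bordism.

Second, in (1) both Lagrangians are parallelisable and Y is stably framed. But Sq²: H³ → H⁵ is nonzero for SU(3) and zero for S³×S⁵. So simply connected ℤ-isomorphic Lagrangians need not be stably homotopy equivalent, and the compatibility hypothesis in [PS4] is necessary.

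Our positive results concern closed Lagrangians and unoriented or oriented bordism. We claim no new sufficient condition for framed or complex bordism. The proofs use classical Floer theory and no Floer homotopy theory.

## 2. Proof of Theorem A

We count four-punctured discs equivariantly with respect to rotation by π. The use of perturbation data parametrised by spheres follows the Floer-theoretic construction of Steenrod squares, as in [Se2]. The argument is motivated by the cyclic symmetry of the Fukaya category [Ga], and by the fact that Wu classes depend only on the symmetric Poincaré complex of a manifold [Ra].

### 2.1. Standard input

We use transversality, compactness and gluing for zero- and one-dimensional moduli spaces in exact Floer theory [Se1, §§8–9]. This includes gluing at a boundary node [BC, §4]. We also use the PSS ring isomorphism HF(L,L) ≅ H\*(L), and the identity
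$$c|_K\cdot\alpha=\alpha\cdot c|_L\qquad(c\in H^*(X)).\tag{2}$$
For an isomorphism, (2) says that κ(c|_L) = c|_K; see [PS1, §1.3].

Represent α and β by cocycles, viewed as finite sets of Hamiltonian chords. Consider a family, over a closed manifold, of disjoint unions of boundary-punctured discs. Label the boundary arcs by L or K, and the punctures correspondingly by α or β.

For regular perturbation data, let 𝓜 be the space of solutions that converge at each puncture to a chord belonging to its label. It is a union of manifolds of various dimensions. Let ev: 𝓜 → Q be a map to a closed manifold, recording the values at boundary marked points and possibly the parameter.

For a generic smooth simplex in Q, count modulo 2 the isolated points of its fibre product with 𝓜. This count is a cocycle. Indeed, exactness excludes bubbling, so the ends of a one-dimensional fibre product come from faces of the simplex or from strip breaking. Fix the main component of a broken solution and the puncture at which it breaks. The number of ways to attach the strip is a coefficient of ∂α or ∂β, and so is even.

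We obtain a class [𝓜] ∈ H\*(Q), possibly inhomogeneous. The same argument applied to a path of perturbation data shows that it is independent of the data. Its value on a closed manifold mapping transversely to Q is the number of isolated points of the fibre product.

In particular, let S be the disc with two punctures, labelled α and β, and one marked point on its L-arc. Let 𝒵 → L be its moduli space. By the usual PSS gluing,
$$z:=[\mathcal Z]=\beta\alpha\in H^*(L).$$
Write z_m for the component of z of degree m.

### 2.2. The nodal count

For a space V put E_nV = (Sⁿ×V×V)/±, where the involution is (s,x,y) ↦ (−s,y,x).

Choose perturbation data p_s on S depending on s ∈ Sⁿ, and put
$$\mathcal M_n=\{(s,u_1,u_2):u_1\in\mathcal Z(p_s),\ u_2\in\mathcal Z(p_{-s})\}/\pm\ \longrightarrow\ E_nL .$$
The involution acts freely on Sⁿ. So this is an ordinary family over ℝPⁿ, and there is no equivariant transversality problem.

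Let P denote Steenrod's external square, and let tr denote the transfer from Sⁿ×L×L.

**Lemma 1.** $[\mathcal M_n]=\sum_m P(z_m)+\sum_{m<m'}\operatorname{tr}(z_m\times z_{m'})$.

*Proof.* We may take p_s regular and independent of s, so that 𝓜_n = E_n𝒵. The resulting classes are compatible under restriction in n. It therefore suffices to compare the two sides on H_\*(E_∞L).

By Thom, H_\*(L) has a basis represented by maps V → L from closed connected manifolds. We take these maps transverse to 𝒵 and its broken strata. By the standard computation of the homology of an extended square [SE], H_\*(E_∞L) is spanned by the classes of V×V′, lying in one fibre, and the classes of E_jV with j ≥ 1.

On V×V′ both sides take the value ⟨z,V⟩⟨z,V′⟩.

The fibre product with E_jV is E_j(𝒵×_L V). It has no isolated points when j ≥ 1, so the left side vanishes on E_jV.

The class P(z_m) can pair nontrivially with E_jV only if 2m = j + 2 dim V. But then m > dim V, so z_m|_V = 0, and the pairing vanishes by naturality. A transfer term evaluates as z_m×z_{m′} on Sʲ×V×V, which is zero. So the right side also vanishes on E_jV. ∎

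Let Δ = ℝPⁿ×L ⊂ E_nL be the diagonal. For generic p_s, the number ⟨[𝓜_n],Δ⟩ counts rigid solutions on two copies of S joined at their marked points.

By the definition of Steenrod squares,
$$P(z_m)|_\Delta=\sum_i t^{m-i}\,Sq^i z_m,$$
where t generates H¹(ℝPⁿ). A transfer term evaluates on Δ as z_m z_{m′} on Sⁿ×L. This is zero modulo 2, also when n = 0. Hence, for n = d − 2i,
$$\langle[\mathcal M_n],\Delta\rangle=\langle Sq^i z_{d-i},[L]\rangle=\langle v_i(L)\cdot\beta\alpha,[L]\rangle .\tag{3}$$

### 2.3. The cobordism

For i > d/2 both sides of (1) vanish. So assume n = d − 2i ≥ 0.

Consider discs with four boundary punctures labelled α, β, α, β, whose arcs are labelled alternately L and K. Their compactified moduli space is an interval [0,1]. Each smooth such disc is conformally a rectangle. Rotation by π is therefore a holomorphic involution ι that preserves all labels.

At one end of the interval the two L-arcs meet. The disc becomes two copies of S joined at their marked points, and ι exchanges the two copies. At the other end the same happens with K in place of L.

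Choose ι-invariant strip-like ends, and perturbation data p_{r,s} for (r,s) ∈ [0,1]×Sⁿ with p_{r,−s} = ι\*p_{r,s}. Near each end, obtain them by gluing generic data of the kind used in §2.2, with zero Hamiltonian term and a fixed almost complex structure near the node. This is again an ordinary family, over [0,1]×ℝPⁿ, so a generic extension over the interior is regular.

Consider the one-dimensional part of its moduli space. The ends given by strip breaking cancel, as in §2.1. By gluing, the remaining ends correspond bijectively to the rigid nodal solutions at r = 0 and r = 1. By (3) and its analogue for K, the numbers of these are the two sides of (1). This proves (1).

Now let α and β be inverse. Applying (1) to the pair (αx, β) gives
$$\langle v_i(L)x,[L]\rangle=\langle v_i(K)\kappa(x),[K]\rangle\qquad(x\in H^*(L)).$$
The case i = 0 says that κ preserves integration. So the left side also equals ⟨κ(vᵢ(L))κ(x),[K]⟩. Poincaré duality gives κ(vᵢ(L)) = vᵢ(K). ∎

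## 3. Proof of Theorem B

### Parts (1) and (2)

Work in the ring H\*(L)×H\*(K), with componentwise Steenrod operations. Write w_n for the pair (w_n(L), w_n(K)), and similarly v_n. Put
$$I(y,y')=\langle y,[L]\rangle+\langle y',[K]\rangle .$$
Let C be the image of H\*(X), and let G be the graph of κ. Both are subrings, and C is closed under Steenrod operations. Theorem A and (2) give
$$C\subset G,\qquad v_n\in G\ \text{ for all } n,\qquad I(G)=0.$$
Moreover, o_j(L) = 0 implies $v_{2^j}\in C$. We never need κ to preserve degrees.

A class in 𝔑_d(X) is determined by its characteristic numbers [CF, §17]. So we must show that I vanishes on every monomial $c\,w_{n_1}\cdots w_{n_r}$ of degree d with c ∈ C.

*Linear monomials.* Let c ∈ C have degree d − n. Wu's formula gives
$$I(c\,w_n)=I(c\cdot Sq\,v)=I\big(Sq(Sq^{-1}c\cdot v)\big)=I(v\cdot Sq^{-1}c\cdot v)=0,\tag{4}$$
since the last argument lies in G.

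*The case d ≤ 4.* The classes w₁ = v₁ and w₂ = v₂ + v₁² lie in G. The only monomial not covered by this or by (4) is w₁w₃ in dimension 4. There the relation 0 = v₄ = w₄ + w₁w₃ + w₂² + w₁⁴ reduces it to the others.

*Choice of a threshold.* In case (1) with d ≥ 5, let N be the least power of two with d ≤ 2N. In case (2), let N be the least power of two with N ≥ 4 and d ≤ 2N+1. In both cases d < 3N.

In case (2) we have two further facts.

- The map κ is induced by a map of integral cochain complexes. It therefore commutes with the Bockstein, so Sq¹G ⊂ G.
- The class w₂(L) = b|_L extends to X, and so does w₁(L). For an oriented brane w₁(L) is zero. For a graded brane, det TL is the restriction of the real line bundle on X defined by the trivialisation of (det_ℂ TX)^{⊗2}. Thus o₀(L) = o₁(L) = 0.

Hence, in both cases, $v_{2^j}\in C$ whenever 2ʲ < N.

*Classes of degree less than N.* We claim that w_n and v_n lie in C for n < N. Argue by induction on n, recalling that v_n is a polynomial in w₁,…,w_n.

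If n is a power of two, use $w_n=v_n+\sum_{a>0}Sq^a v_{n-a}$. Otherwise write n = 2ʲ + r with 0 < r < 2ʲ. By Wu's formula [MS, Problem 8-A], $Sq^r w_{2^j}$ equals $\binom{2^j-1}{r}w_n=w_n$ plus products of lower classes. This proves the claim.

*Conclusion.* Absorb into c all factors of degree less than N. At most two factors remain. If at most one remains, use I(C) = 0 or (4).

If two remain, each is w_N, or possibly w_{N+1} in case (2). By the claim,
$$w_N\in v_N+C,\qquad w_{N+1}\in v_{N+1}+Sq^1v_N+C .$$
So the monomial lies in G, and I vanishes on it. ∎

### Part (3)

Localised at 2, the spectrum MSO is a wedge of shifts of Hℤ_(2) and H𝔽₂ [BLP]. By the Thom isomorphism, the 2-local bordism class of f: V → X is therefore determined by the homology classes f_\*(θ(TV)∩[V]), where θ runs through H\*(BSO;𝔽₂) and H\*(BSO;ℤ).

For mod 2 classes θ, these agree for L and K by part (2). Every integral class θ is a polynomial in Pontryagin classes plus the integral Bockstein of a mod 2 class [MS, §15].

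The Bockstein terms agree, because capping with an integral fundamental class commutes with Bocksteins up to sign. The Pontryagin terms agree, because pᵢ(L) and pᵢ(K) are restrictions of (−1)ⁱc_{2i}(X), and [L] = [K] in H_d(X;ℤ) [PS1, §1.3].

So [L] − [K] has odd order. Finally, Ω_\*^{SO}(X) has no odd torsion when H_\*(X;ℤ) has none [CF, §15]. This applies in particular to a point. ∎

## 4. Proof of Theorem C

We show that Y is T\*SU(3) with one subcritical handle attached, and then find a second Lagrangian in it. Everything is equivariant under matrix transposition. Subcritical handles attached to T\*ℂP² are used for a different purpose in [W].

### 4.1. Two general lemmas

The first lemma adapts the argument of Fukaya–Seidel–Smith and Nadler for nearby Lagrangians, in the form given in [A2, Appendix C].

**Lemma 2.** *Let K be a closed connected d-manifold with finite fundamental group. Let X be obtained from D\*K, up to Liouville deformation, by attaching Weinstein handles of indices between 3 and d−1. Fix a grading of X, and let R be ℤ or 𝔽₂.*

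*Let L ⊂ X be a closed connected exact graded Lagrangian with π₁L → π₁X onto. If R = ℤ, assume that L and K are relatively Pin for the same background class. Then L is isomorphic over R to K with a suitable brane structure.*

*Proof.* Let D be a cotangent fibre avoiding the attaching regions. We use three known results.

- Cocores of critical handles generate the wrapped Fukaya category [CDGG, GPS1].
- Subcritical handle attachment does not change the wrapped Fukaya category of a Weinstein manifold [GPS1, Corollary 1.29].
- A cotangent fibre generates the wrapped category of T\*K. Its endomorphism algebra is C_{−\*}(ΩK;R) when the background class makes the zero section a brane [A1, GPS2].

Hence D generates the wrapped category of X, and 𝒜 = CW\*(D,D) has H^{>0}𝒜 = 0 and H⁰𝒜 = R[π₁K]. The functor CW\*(D,−) to 𝒜-modules is fully faithful. The module 𝒫 = CF\*(D,L) has finitely generated cohomology.

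Suppose first that K is simply connected. Let k be a finite residue field of R. Then
$$\operatorname{Ext}^*_{\mathcal A\otimes k}(\mathcal P\otimes k,\mathcal P\otimes k)=H^*(L;k).$$
In particular 𝒫⊗k is nonzero. Let m ≤ m′ be the lowest and highest degrees of its cohomology. Since 𝒜⊗k has no cohomology in positive degrees and has H⁰ = k, truncation gives
$$\operatorname{Ext}^{m-m'}=\operatorname{Hom}_k(H^{m'},H^m)\neq0 .$$
As H\*(L;k) vanishes in negative degrees, m = m′. Then End_k(Hᵐ) = H⁰(L;k) = k, so the cohomology is one-dimensional. This holds for every k. By universal coefficients, H\*𝒫 is a single copy of R.

In general, π₁X = π₁K. The universal cover of X is obtained from the disc cotangent bundle of the universal cover of K by attaching subcritical handles. The preimage L̃ of L is connected, and CF\*(D,L) = CF\*(D̃,L̃) for one lift D̃ of D. So H\*𝒫 is again a single copy of R.

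A module with cohomology in one degree is determined by that degree and the action of H⁰𝒜. Here the action is a character π₁K → R^×. The module of K has the same form, since K meets D transversely once. Shifting the grading of K realises every degree, and changing its Pin structure realises every character. Full faithfulness finishes the proof. ∎

The second lemma is a standard patching argument for plurisubharmonic functions; compare [CE]. For a strictly plurisubharmonic function ψ, write ω_ψ = −dd^cψ.

**Lemma 3.** *Let ψ be an exhausting strictly plurisubharmonic function on a complex manifold. Let U be an open set containing {ψ ≤ r}, and let ρ be strictly plurisubharmonic on U. Let Λ ⊂ {ψ < r} be a compact ω_ρ-Lagrangian without boundary.*

*Then there is a compactly supported diffeomorphism h such that h(Λ) is ω_ψ-Lagrangian. If a holomorphic involution preserves ψ, U and ρ, then h can be chosen to commute with it.*

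*Proof.* Choose r′ > r with {ψ ≤ r′} ⊂ U. For a large constant T, we have T(ψ−r) < ρ−1 near Λ and T(ψ−r) > ρ+1 near {ψ = r′}.

Let θ be the regularised maximum of ρ and T(ψ−r) on {ψ ≤ r′}, extended by T(ψ−r) elsewhere. It is strictly plurisubharmonic and equals ρ near Λ. The linear interpolation from θ to T(ψ−r) is strictly plurisubharmonic and is constant outside a compact set. Moser's argument gives h. Each step respects the involution. ∎

### 4.2. The hypersurface

For 0 ≤ a ≤ 1/3 let
$$Y_a=\{M\in \mathrm{Mat}_3(\mathbb C):\det M-aM_{33}=1\},\qquad \varphi(M)=\sum_{i,j}|M_{ij}|^2,\qquad\sigma(M)=M^T .$$
Write
$$M=\begin{pmatrix}A&x\\ y^T&m\end{pmatrix},\qquad \delta=\det A,$$
with A a 2×2 matrix. The equation of Y_a becomes
$$m(\delta-a)-y^T\operatorname{adj}(A)\,x=1.\tag{5}$$

**Lemma 4.** *Each Y_a is smooth. On Y₀, the critical set of φ is the Morse–Bott minimum SU(3). For a > 0, every critical point has φ < 4, except M₀ = diag(0,0,−1/a). There φ ≥ 9, and the Hessian is nondegenerate of index 4. Its restriction to the fixed locus of σ is nondegenerate of index 3.*

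*Proof.* Let E = diag(0,0,1). The differential of the defining polynomial is cof(M) − aE, and
$$M^T(\operatorname{cof}M-aE)=\det M\cdot I-aM^TE .$$
The first two columns of MᵀE vanish. So if the differential vanishes, then det M = 0 and am = 0, which is impossible on Y_a. Thus Y_a is smooth.

At a critical point of φ we have $\bar M=\mu(\operatorname{cof}M-aE)$ for some μ ≠ 0. Hence
$$M^T\bar M=\mu(\det M\cdot I-aM^TE).\tag{6}$$
If a = 0, then M is a multiple of a unitary matrix and has determinant 1, so M ∈ SU(3). For g ∈ SU(3) and H traceless Hermitian we have φ(ge^H) = tr e^{2H}. So this minimum is Morse–Bott.

Let a > 0. The left side of (6) is Hermitian, and the (3,1) and (3,2) entries of the right side vanish. So the (1,3) and (2,3) entries vanish too, which says y = 0. Applying σ gives x = 0.

Now (5) and (6) read
$$m(\delta-a)=1,\qquad |m|^2=\mu,\qquad A^T\bar A=\mu m\delta\, I_2 .$$
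The last equation forces $A^T\bar A=|\delta|I_2$. Thus |A|² = 2|δ| and |δ| = |m|²mδ.

If δ ≠ 0, then |m| = 1 and |δ−a| = 1, so φ = 2|δ|+1 ≤ 3+2a < 4. If δ = 0, then A = 0 and M = M₀.

Near M₀, solve (5) for m. To second order,
$$\varphi=a^{-2}+|A|^2+2a^{-3}\operatorname{Re}\det A+|x|^2+|y|^2 .$$
Relative to |A|², the form 2 Re det A has eigenvalues +1 and −1. Each has multiplicity 4 on all 2×2 matrices, and multiplicity 3 on symmetric ones. Since a⁻³ > 1, the statements about the Hessian follow. ∎

Put Y = Y_{1/3}, and let Y′ be the fixed locus of σ in Y. It is a smooth hypersurface in the space ℂ⁶ of symmetric matrices.

For k ≥ 2, let Q_k = {ξ ∈ ℂ^{k+1} : Σξᵢ² = 1}. The only critical set of |ξ|² on Q_k is the Morse–Bott minimum Sᵏ. Define
$$X_k=(Y\times Q_k)/\big((M,\xi)\sim(M^T,-\xi)\big),$$
with the Stein structure given by φ + |ξ|². Let t ∈ H¹(X_k) classify the double cover. Put
$$F=SU(3)^\sigma\cong SU(3)/SO(3),\qquad K_k=(SU(3)\times S^k)/\pm .$$

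**Lemma 5.** *Up to Liouville deformation:*

- *Y is D\*SU(3) with one 4-handle attached;*
- *Y′ is D\*F with one 3-handle attached;*
- *X_k is D\*K_k with handles of indices between 4 and k+4 attached.*

*All these handles are subcritical.*

*Proof.* By Lemma 4, the domains Y_a ∩ {φ ≤ 4} form a smooth family of Liouville domains for 0 ≤ a ≤ 1/3.

At a = 0 the only critical set is a Morse–Bott minimum of half the dimension. The Liouville form vanishes along it, so it is Lagrangian. The backward Liouville flow carries the domain into a thin tubular neighbourhood of it. The linearised Liouville field is the radial field on its normal bundle, so Weinstein's neighbourhood theorem identifies the domain, up to deformation, with the disc cotangent bundle.

At a = 1/3, the only critical point above level 4 is M₀. This proves the first statement.

The gradient of φ is tangent to the fixed locus of σ. So critical points on the fixed locus are critical on Y_a, and the same argument proves the second statement.

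For X_k, use the level φ + |ξ|² = 5. Above it the only critical set is {M₀}×ℝPᵏ, which is Morse–Bott of index 4. A small perturbation replaces it by nondegenerate critical points of indices between 4 and k+4, while dim K_k = k+8. ∎

We regard SU(3), F and K_k as Lagrangians in Y, Y′ and X_k by means of this deformation. The class t restricts on K_k to the class of the cover SU(3)×Sᵏ.

### 4.3. The second Lagrangian

**Lemma 6.** *(Y, ω_φ) contains a σ-invariant Lagrangian Λ ≅ S³×S⁵ such that σ|_Λ extends to an involution of S³×D⁶. The fixed locus Λ^σ is the sphere bundle of a rank 4 vector bundle over S².*

*Proof.* Here a = 1/3. On U = {|δ−a| < a} ⊂ Y, let s = δ^{1/4} be the principal root, and set
$$g=s^{-2}A\in SL_2(\mathbb C),\quad p=sx,\quad q=sy,\quad \zeta=\frac{2(\delta-a)}{a},\quad \tau=\frac{am}{2}.$$
By (5), these coordinates identify U with
$$\{\tau\zeta-q^Tg^{-1}p=1,\ |\zeta|<2\}.$$
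The involution σ replaces g by gᵀ and exchanges p and q. Define
$$\Lambda_0=\{g\in SU(2),\ \tau=\bar\zeta,\ p=-g\bar q\}\subset U .$$
On Λ₀ the equation becomes |ζ|² + |q|² = 1, so Λ₀ ≅ S³×S⁵.

Since gᵀḡ = I on SU(2), the involution preserves Λ₀. It acts by
$$(g,\zeta,q)\mapsto(g^T,\zeta,-g\bar q).$$
This formula also defines an involution of S³×D⁶.

The symmetric matrices in SU(2) form a 2-sphere. For each of them, q ↦ −g q̄ is an antilinear involution of ℂ², whose fixed space has real dimension 2. Together with the coordinate ζ, this gives the stated description of the fixed locus.

Consider the σ-invariant strictly plurisubharmonic function
$$\rho=|g|^2+|\zeta|^2+|\tau|^2+|p|^2+|g^{-T}q|^2+|q|^2+|g^{-1}p|^2$$
on U. It is a sum of squared norms of holomorphic functions, which come in pairs:
$$(g_{11},g_{22}),\quad(g_{12},g_{21}),\quad(\zeta,\tau),\quad\big(p_i,(g^{-T}q)_i\big),\quad\big(q_i,(g^{-1}p)_i\big).$$
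On Λ₀ the two members of each pair are complex conjugate up to sign. Their contributions to ω_ρ therefore cancel, and Λ₀ is ω_ρ-Lagrangian.

Let ψ = |δ−a|² + εφ. On Λ₀ we have |δ−a| ≤ a/2. So for small ε > 0,
$$\Lambda_0\subset\{\psi<a^2/2\},\qquad\{\psi\le a^2/2\}\subset U .$$
Lemma 3 moves Λ₀ equivariantly to an ω_ψ-Lagrangian. Apply Lemma 3 again, with (φ, Y, ψ) in place of (ψ, U, ρ) and r large. This gives the required ω_φ-Lagrangian Λ. ∎

We obtain Lagrangians
$$\Lambda\subset Y,\qquad \Lambda^\sigma\subset Y',\qquad L_k=(\Lambda\times S^k)/\pm\ \subset X_k .$$

### 4.4. The isomorphisms

The hypersurfaces Y, Y′ and Q_k carry nowhere vanishing residue volume forms. The involutions preserve these up to sign, so the square of the product form descends to X_k. Thus all our ambient manifolds are graded. All our Lagrangians have finite fundamental group, so they are exact and admit gradings.

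Apply Lemma 2 to Λ ⊂ Y over ℤ, with b = 0. This proves **Theorem C(1)**.

Next apply Lemma 2 to Λ^σ ⊂ Y′ over 𝔽₂. It shows that Λ^σ and F are 𝔽₂-isomorphic. The manifold Λ^σ bounds a disc bundle, whereas the Wu manifold has w₂w₃[F] = 1.

For d > 5, multiply both by the zero section of T\*S^{d−5}. By the Künneth formula they remain isomorphic. They are distinguished in bordism by w₂w₃ times the top class of the sphere. This proves **Theorem C(3)**.

Finally consider L_k and K_k, of dimension d = k+8. Both fibre over ℝPᵏ with 2-connected fibres. So their cohomology in degrees at most 2 is detected on the section given by a σ-fixed point.

In both fibres the fixed locus has codimension 3. Along the section the tangent bundle is therefore TℝPᵏ ⊕ ℝ⁵ ⊕ 3λ, where λ is the tautological line bundle. Hence, for both manifolds,
$$w\equiv(1+t)^{k+4}\quad\text{in degrees}\le2.\tag{7}$$
So both are relatively Pin for $b=\binom{k+4}{2}t^2$. They are orientable when k is even, and spin with b = 0 when 4 divides k.

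We have π₁X_k = ℤ/2, and the preimage Λ×Sᵏ of L_k in the double cover is connected. So π₁L_k → π₁X_k is onto. By Lemma 2, L_k and K_k are ℤ-isomorphic.

### 4.5. The characteristic number

For a closed (k+8)-manifold V with a class t ∈ H¹(V), put
$$\hat w=w(V)\,(1+t)^{-(k+4)},\qquad n(V)=\langle t^{k-2}\,\hat w_4\,\hat w_6,[V]\rangle .$$
This number is an invariant of bordism over ℝP^∞, and hence of bordism in X_k.

By Lemma 6, L_k bounds (S³×D⁶×Sᵏ)/±, and t extends over this manifold. So n(L_k) = 0, and all Stiefel–Whitney numbers of L_k vanish.

The bundle K_k → ℝPᵏ is the restriction of the Borel construction of (SU(3),σ). Thus ŵ is the restriction of the equivariant class w^σ(1+t)⁻³, where w^σ is the total equivariant Stiefel–Whitney class of TSU(3).

We use the localisation formula for involutions [KS]. For a polynomial γ in t and the equivariant Stiefel–Whitney classes,
$$\int_{SU(3)}\gamma=\int_F\frac{\gamma|_F}{e(\nu)}\ \in\ \mathbb F_2[t^{\pm1}],$$
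where e(ν) is the equivariant Euler class of the normal bundle ν of F.

The cohomology of F has basis 1, x₂, x₃, x₂x₃, and w(F) = 1 + x₂ + x₃. Since SU(3) is parallelisable, w(ν) = w(F)⁻¹ = 1 + x₂ + x₃. The involution acts on the rank 3 bundle ν by −1. Therefore
$$e(\nu)=t^3+tx_2+x_3,$$
$$\hat w|_F=(1+x_2+x_3)\big(1+(1+t)^{-2}x_2+(1+t)^{-3}x_3\big).$$
Use the expansions (1+t)⁻² = 1+t²+t⁴+⋯ and (1+t)⁻³ = 1+t+t⁴+t⁵+⋯. They give
$$\hat w_4|_F=t^2x_2+tx_3,\qquad \hat w_6|_F=t^4x_2+t\,x_2x_3 .$$
The product of these two classes is t⁵x₂x₃. So the fibre integral of ŵ₄ŵ₆ is t², and
$$n(K_k)=\langle t^k,[\mathbb{RP}^k]\rangle=1 .$$
Thus [L_k] ≠ [K_k] in 𝔑_{k+8}(X_k) for every k ≥ 2.

For k = 2 we have t³ = 0, so w(K₂) = (1+t²)ŵ. By (7), ŵ₂ = 0. Hence
$$w_4w_6=\hat w_4\hat w_6+t^2\hat w_4^2 .$$
Since ŵ₄²|_F = 0, the second term integrates to zero. So w₄w₆[K₂] = 1, while w₄w₆[L₂] = 0. This proves **Theorem C(2)**. ∎

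## References

[A1] M. Abouzaid, *A cotangent fibre generates the Fukaya category*, Adv. Math. 228 (2011); *On the wrapped Fukaya category and based loops*, J. Symplectic Geom. 10 (2012).

[A2] M. Abouzaid, *Nearby Lagrangians with vanishing Maslov class are homotopy equivalent*, Invent. Math. 189 (2012).

[BC] P. Biran, O. Cornea, *Quantum structures for Lagrangian submanifolds*, arXiv:0708.4221.

[BLP] W. Browder, A. Liulevicius, F. Peterson, *Cobordism theories*, Ann. of Math. 84 (1966).

[CDGG] B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini, R. Golovko, *Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors*, arXiv:1712.09126.

[CE] K. Cieliebak, Y. Eliashberg, *From Stein to Weinstein and Back*, AMS, 2012.

[CF] P. Conner, E. Floyd, *Differentiable Periodic Maps*, Springer, 1964.

[Ga] S. Ganatra, *Cyclic homology, S¹-equivariant Floer cohomology and Calabi–Yau structures*, Geom. Topol. 27 (2023).

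[GPS1] S. Ganatra, J. Pardon, V. Shende, *Sectorial descent for wrapped Fukaya categories*, J. Amer. Math. Soc. 37 (2024).

[GPS2] S. Ganatra, J. Pardon, V. Shende, *Microlocal Morse theory of wrapped Fukaya categories*, Ann. of Math. 199 (2024).

[KS] C. Kosniowski, R. Stong, *Involutions and characteristic numbers*, Topology 17 (1978).

[MS] J. Milnor, J. Stasheff, *Characteristic Classes*, Princeton, 1974.

[PS1] N. Porcelli, I. Smith, *Bordism of flow modules and exact Lagrangians*, arXiv:2401.11766.

[PS2] N. Porcelli, I. Smith, *Spectral Floer theory and tangential structures*, arXiv:2411.03257.

[PS3] N. Porcelli, I. Smith, *Open-closed maps and spectral local systems*, arXiv:2509.21483.

[PS4] N. Porcelli, I. Smith, *Bordism from quasi-isomorphism*, arXiv:2509.21587.

[Ra] A. Ranicki, *The algebraic theory of surgery I, II*, Proc. London Math. Soc. 40 (1980).

[Se1] P. Seidel, *Fukaya Categories and Picard–Lefschetz Theory*, EMS, 2008.

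[Se2] P. Seidel, *The equivariant pair-of-pants product in fixed point Floer cohomology*, Geom. Funct. Anal. 25 (2015).

[SE] N. Steenrod, D. Epstein, *Cohomology Operations*, Princeton, 1962.

[W] A. Ward, *A Weinstein manifold without any spherical Fukaya category*, arXiv:2611.24930.
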